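\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{definition}[thm]{Definition}

\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\up}{{\uparrow}}
\newcommand{\dn}{{\downarrow}}
\newcommand{\cat}{{}^\frown}
\DeclareMathOperator{\ran}{ran}

\title{Rado's conjecture implies Galvin's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Rado's conjecture is equivalent to Galvin's conjecture, which asserts that a poset is a union of countably many chains whenever all of its subsets of size~$\aleph_1$ are. This follows from an infinite version of Dilworth's theorem, proved in ZFC: a poset is a union of countably many chains if and only if its tree of antichains is special and it omits an explicit configuration of size~$\aleph_1$. The proof uses elementary submodels that split the poset.
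\end{abstract}

\maketitle

The plan of this paper is borrowed from the work of Farah and Magidor on Corson compacta (\cite{FM}), which has an antecedent in \cite{Bandlow}. They prove a reflection theorem by showing that countable elementary submodels \emph{split} the given space, and then assembling a global object along a chain of splitting models. We introduce a notion of splitting for posets, and assemble a partition into chains along a tree of splitting models. The use of special trees in this subject is due to Todor\v cevi\'c (\cite{T83}). Connected components of the incomparability graph and Perles's example (\cite{Perles}) also play a central role in the work of Abraham and Pouzet (\cite{AP}).

Call a poset a \emph{$\sigma$-chain} if it is a union of countably many chains. By Dilworth's theorem (\cite{Dilworth}), a poset is a union of $n<\omega$ chains if and only if all of its subsets of size at most $n+1$ are. \emph{Galvin's conjecture}, from 1968, is the statement that a poset is a $\sigma$-chain if all of its subsets of size at most $\aleph_1$ are. \emph{Rado's conjecture} (\cite{Rado}) is its restriction to interval orders. See \cite{T11} and \cite{Dorais} for the history of both.

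Todor\v cevi\'c proved that Rado's conjecture is equivalent to a reflection principle for special trees, and that it is consistent relative to a supercompact cardinal (\cite{T83}). He also showed that it implies Galvin's conjecture for posets of dimension two (see the introduction to \cite{AP}; for his work on posets of finite dimension see \cite{T11} and \cite{Dorais}). Abraham and Pouzet proved Galvin's conjecture for posets with no infinite antichains (\cite{AP}). The question whether Rado's conjecture implies Galvin's conjecture for all posets has remained open; see \cite{Honzik} and \cite{Salinas} for recent accounts of the status of the latter conjecture. The answer is positive, and $\aleph_1$ plays no special role in it.

\begin{theorem}\label{T.1}
For every cardinal $\kappa\geq\aleph_2$ the following are equivalent.
\begin{enumerate}
\item\label{1.T} A poset is a $\sigma$-chain if all of its subsets of size less than $\kappa$ are.
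\item\label{2.T} A family of nonempty intervals of a linear order is a union of countably many subfamilies of pairwise disjoint intervals if all of its subfamilies of size less than $\kappa$ are.
\item\label{3.T} A tree is special if all of its subsets of size less than $\kappa$ are.
\end{enumerate}
In particular, Rado's conjecture and Galvin's conjecture are equivalent.
\end{theorem}

Theorem~\ref{T.1} comes from a characterization of $\sigma$-chains that needs no additional axioms. For a poset $P$, let $T(P)$ be the tree of all sequences of pairwise incomparable elements of $P$ whose length is a countable successor ordinal, ordered by end-extension. A \emph{Perles sequence} in $P$ is a strictly increasing or strictly decreasing sequence $(x_\xi:\xi<\omega_1)$ such that for all $\alpha<\beta<\omega_1$ some $y_{\alpha\beta}\in P$ is incomparable with $x_\xi$ exactly when $\alpha<\xi\leq\beta$.

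\begin{theorem}\label{T.2}
A poset $P$ is a $\sigma$-chain if and only if $T(P)$ is special and $P$ contains no Perles sequence.
\end{theorem}

\section{Posets and trees}

\subsection{Background on posets}
Fix a poset $P$. For $A\subseteq P$ we write
\[
\dn A=\{z\in P: z\leq a\text{ for some }a\in A\},
\]
and define $\up A$ dually. A \emph{down-set} is a set $D$ such that $D=\dn D$. By an interval of a linear order we mean a convex subset.

\subsubsection{Incomparability}\label{S.perp}
We write $x\perp y$ if neither $x\leq y$ nor $y\leq x$, and
\[
A^\perp=\{z\in P: z\perp a\text{ for all }a\in A\}.
\]
Braces are omitted in $\dn x$, $\up x$ and $x^\perp$. The set $x^\perp$ is convex: if $u\leq z\leq v$ and both $u$ and $v$ are incomparable with $x$, then so is $z$.

\subsubsection{Connected sets}
A \emph{path} is a finite sequence $u_0,\dots,u_k$ such that $u_i\perp u_{i+1}$ for $i<k$. A nonempty $K\subseteq P$ is \emph{connected} if any two of its points are joined by a path in $K$. Every subset of $P$ is partitioned into its maximal connected subsets, called its \emph{components}.

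\subsubsection{Directed sets}
A nonempty $I\subseteq P$ is \emph{$\sigma$-directed} if each of its countable subsets has an upper bound in $I$.

\begin{lemma}\label{L.connected}
Suppose that $I$ is $\sigma$-directed, $L\subseteq I$ is connected, and $L\setminus\up b$ has an upper bound in $I$ for every $b\in I$. Then $L$ has an upper bound in $I$.
\end{lemma}

\begin{proof}
Pick $b_0\in L$, and let $b_{k+1}\in I$ be an upper bound for $L\setminus\up b_k$. If $z\leq b_k$ and $z'\in L\cap z^\perp$, then $b_k\not\leq z'$, hence $z'\leq b_{k+1}$. By induction along paths starting at $b_0$, every element of $L$ is below some $b_k$. An upper bound for $\{b_k:k<\omega\}$ in $I$ is as required.
\end{proof}

\subsection{The tree of antichains}
A \emph{tree} is a poset in which the predecessors of each element are well-ordered. We allow several minimal elements and branching at limit levels, so a subset of a tree is a tree. A tree $T$ is \emph{special} if it has a \emph{specializing function}, that is, some $f\colon T\to\omega$ such that $s<t$ implies $f(s)\neq f(t)$.

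An \emph{antichain sequence} in $P$ is a sequence $s$ of countable length, possibly empty, such that $s(\xi)\perp s(\eta)$ for $\xi\neq\eta$. Thus $T(P)$ consists of the antichain sequences that have a last term. Concatenation is denoted by $s\cat t$, and a point is identified with a sequence of length one.

\begin{lemma}\label{L.special}
If $S\subseteq T(P)$ and the set of last terms of elements of $S$ is a $\sigma$-chain, then $S$ is special.
\end{lemma}

\begin{proof}
Cover that set by chains $C_n$, for $n<\omega$, and let $f(t)$ be the least $n$ such that the last term of $t$ is in $C_n$. If $t$ properly extends $s$ then their last terms are incomparable, and so $f(s)\neq f(t)$.
\end{proof}

\subsection{Perles sequences}
The next proof is the argument of \cite{Perles}.

\begin{lemma}\label{L.Perles}
If $P$ contains a Perles sequence, then some subset of $P$ of size $\aleph_1$ is not a $\sigma$-chain.
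\end{lemma}

\begin{proof}
Let $x_\xi$ and $y_{\alpha\beta}$ be as in the definition. By duality we may assume that the sequence is increasing. The point $y_{\gamma\delta}$ is comparable with $x_\gamma$ and $x_{\delta+1}$, but not with $x_\delta$. Hence $x_\gamma\leq y_{\gamma\delta}\leq x_{\delta+1}$. If $\alpha<\gamma<\delta<\beta$ then $y_{\alpha\beta}$ is incomparable with $x_\gamma$ and $x_{\delta+1}$, and therefore with $y_{\gamma\delta}$.

Suppose that the points $y_{\alpha\beta}$ are covered by chains $C_n$, for $n<\omega$. For each $\alpha$ fix $n(\alpha)$ such that $y_{\alpha\beta}\in C_{n(\alpha)}$ for uncountably many $\beta$. Fix $\alpha<\gamma$ with $n(\alpha)=n(\gamma)=n$. There are $\delta>\gamma$ and $\beta>\delta$ such that both $y_{\gamma\delta}$ and $y_{\alpha\beta}$ are in $C_n$, which is impossible.
\end{proof}

The absence of Perles sequences will be used only through the following lemma and its dual.

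\begin{lemma}\label{L.noPerles}
Suppose that $P$ contains no Perles sequence and $I\subseteq P$ is $\sigma$-directed. Then there is $a\in I$ such that every connected subset of $I\cap\up a$ has an upper bound in $I$.
\end{lemma}

\begin{proof}
Say that a set is \emph{unbounded} if it has no upper bound in $I$, and let
\[
Z(a,b)=\{z\in I: a\leq z,\ b\not\leq z\}.
\]
If the conclusion fails, then by Lemma~\ref{L.connected} for every $a\in I$ there is $b\in I$ such that $Z(a,b)$ is unbounded. Note that $Z(a,b)$ grows with $b$.

We choose an increasing sequence $x_\xi\in I$, for $\xi<\omega_1$, so that every $Z(x_\xi,x_{\xi+1})$ is unbounded. The point $x_0$ is arbitrary, and at limit stages we take an upper bound of the earlier points. Suppose that $x_\xi$ has been chosen for $\xi\leq\beta$. For each $\alpha<\beta$ pick $y_{\alpha\beta}\in Z(x_\alpha,x_{\alpha+1})$ such that $y_{\alpha\beta}\not\leq x_\beta$. Pick $b\in I$ such that $Z(x_\beta,b)$ is unbounded, and let $x_{\beta+1}\in I$ be an upper bound for $\{x_\beta,b\}\cup\{y_{\alpha\beta}:\alpha<\beta\}$.

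The sequence is strictly increasing because each $Z(x_\xi,x_{\xi+1})$ is nonempty. For $\alpha<\beta$ we have
\[
x_\alpha\leq y_{\alpha\beta}\leq x_{\beta+1},\qquad x_{\alpha+1}\not\leq y_{\alpha\beta},\qquad y_{\alpha\beta}\not\leq x_\beta .
\]
So $y_{\alpha\beta}\perp x_\xi$ if and only if $\alpha<\xi\leq\beta$, and we have found a Perles sequence.
\end{proof}

\section{Elementary submodels}

Fix a poset $P$ and a regular cardinal $\theta$ large enough for $H_\theta$ to contain the power sets of $P$ and of $T(P)\times\omega_1$. A \emph{model} is a countable elementary submodel of $H_\theta$ that has $(P,\leq)$ as an element. We use freely that a countable set which belongs to a model is included in it, and that the union of a nonempty countable chain of models is a model (see \cite{Dow}).

\begin{definition}\label{D.split}
Suppose that $M$ is a model and $x\in P$. An \emph{$M$-neighbourhood} of $x$ is a set $W\in M$ such that $x\in W\subseteq P$. An \emph{$M$-witness} for $x$ is an $M$-neighbourhood $Y$ of $x$ such that $x$ is comparable with every element of $Y\cap M$. The model $M$ \emph{splits} $P$ if every point of $P$ has an $M$-witness.

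We write $x\equiv_M x'$ if every down-set of $P$ that belongs to $M$ contains both or neither of $x$ and $x'$. An \emph{$M$-cell} is a connected set included in a single $\equiv_M$-class.
\end{definition}

These notions do not change when the order is reversed, since the complement of a down-set is a down-set of the reversed order. The intersection of an $M$-witness for $x$ with an $M$-neighbourhood of $x$ is an $M$-witness for $x$.

A witness need not be a chain, but it behaves like one on the points that the model can tell apart.

\begin{lemma}\label{L.same}
If $Y$ is an $M$-witness for both $x$ and $x'$, and $x\not\equiv_M x'$, then $x$ and $x'$ are comparable.
\end{lemma}

\begin{proof}
We may assume that $x\in D$ and $x'\notin D$ for a down-set $D\in M$. Suppose $x\perp x'$. Let $z\in Y\cap D\cap M$ and $z'\in (Y\setminus D)\cap M$. Each of them is comparable with both $x$ and $x'$. Since $D$ is a down-set, $z\leq x'$ and $x\leq z'$. Since $x\not\leq x'$ we cannot have $x\leq z$. Therefore $z\leq x\leq z'$.

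By elementarity, every element of $Y\cap D$ is below every element of $Y\setminus D$. In particular $x\leq x'$, contrary to our assumption.
\end{proof}

\begin{lemma}\label{L.directed}
Suppose that $Y$ is an $M$-witness for $x$ and $Y\cap M\cap\up x=\emptyset$. Then $x$ is an upper bound for $Y\cap M$, and $Y$ is $\sigma$-directed.
\end{lemma}

\begin{proof}
The first assertion is immediate. Hence every countable subset of $Y$ that belongs to $M$ has an upper bound in $Y$, namely $x$. The second assertion follows by elementarity.
\end{proof}

\begin{lemma}\label{L.bounds}
Suppose that $P$ contains no Perles sequence and $M$ splits~$P$. If $W\in M$ is a subset of $P$ that meets an $M$-cell $L$, then $L$ has both an upper bound and a lower bound in $W$.
\end{lemma}

\begin{proof}
By duality it suffices to find an upper bound. Fix $x\in W\cap L$ and an $M$-witness $Y\subseteq W$ for $x$. If $x\leq z$ for some $z\in Y\cap M$, then the down-set $\dn z$ belongs to $M$ and contains $x$. It therefore includes $L$, and we are done.

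Otherwise Lemma~\ref{L.directed} applies. Then $I=\dn Y$ is a $\sigma$-directed down-set in~$M$ that contains $x$, and hence $L\subseteq I$. By elementarity there is $a\in I\cap M$ as in Lemma~\ref{L.noPerles}, and $a$ is below an element of $Y\cap M$. Thus $a\leq x$. Since $P\setminus\up a$ is a down-set in $M$, we have $L\subseteq\up a$. By the choice of $a$, the set $L$ has an upper bound in $I$, and so it has one in $Y$.
\end{proof}

\begin{definition}
For a nonempty $K\subseteq P$, a set $W\subseteq K$ is \emph{thin in $K$} if $K\cap A^\perp\neq\emptyset$ for every countable $A\subseteq W$.
\end{definition}

For example, the empty set and the sets $K\cap u^\perp$, for $u\in K$, are thin in~$K$.

\begin{lemma}\label{L.cover}
Suppose that $M$ splits $P$, that $K\in M$ is a connected set with more than one element, and that $x\in K$. Then $K\cap x^\perp$ is covered by finitely many sets that belong to $M$ and are thin in $K$.
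\end{lemma}

\begin{proof}
We first find $a\in K\cap M$ and a set $W\in M$, thin in $K$, such that
\begin{equation}\label{Eq.top}
K\cap x^\perp\cap\up a\subseteq W.
\end{equation}
If $x\leq a$ for some $a\in K\cap M$, take this $a$ and $W=\emptyset$. Otherwise fix an $M$-witness $Y\subseteq K$ for $x$. It is $\sigma$-directed by Lemma~\ref{L.directed}.

Suppose that $K\not\subseteq\dn Y$. Pick $a\in (K\setminus\dn Y)\cap M$ and let
\[
W=\{z\in K\cap\up a: z\text{ is not an upper bound for }Y\}.
\]
Then $W\in M$, and \eqref{Eq.top} holds because $x\in Y$. Given a countable $A\subseteq W$, for each $z\in A$ pick $y_z\in Y$ with $y_z\not\leq z$, and let $y\in Y$ be above all $y_z$. For $z\in A$ we have $y\not\leq z$, and also $z\not\leq y$ since $a\notin\dn Y$. So $W$ is thin in $K$.

Now suppose that $K\subseteq\dn Y$. Then $K$ is $\sigma$-directed. Being connected and not a singleton, it has no largest element. Lemma~\ref{L.connected}, with $I=L=K$, gives $a\in K$ such that $K\setminus\up a$ has no upper bound in $K$. By elementarity we may take $a\in M$. Let $W=K\cap\up a$, so that \eqref{Eq.top} holds. Given a countable $A\subseteq W$, fix an upper bound $b\in K$ for $A$ and then $y\in K\setminus\up a$ with $y\not\leq b$. Then $y\in A^\perp$, and $W$ is thin in $K$.

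This proves \eqref{Eq.top}. Dually, there are $a'\in K\cap M$ and $W'\in M$, thin in $K$, such that $K\cap x^\perp\cap\dn a'\subseteq W'$. By elementarity there is a path $a=u_0,\dots,u_k=a'$ in $K\cap M$. Suppose that $z$ is comparable with every $u_i$ and $z\notin\up a$. Then $z\leq u_0$. If $z\leq u_i$ and $i<k$, then $u_{i+1}\not\leq z$ and hence $z\leq u_{i+1}$. Thus $z\in\dn a'$. We conclude that
\[
K\cap x^\perp\subseteq W\cup W'\cup\bigcup_{i\leq k}(K\cap u_i^\perp).\qedhere
\]
\end{proof}

\begin{lemma}\label{L.cells}
Suppose that $P$ contains no Perles sequence, $M$ splits $P$, and $K\in M$ is a connected set with more than one element.
\begin{enumerate}
\item\label{1.cells} If $W\in M$ is thin in $K$ and $\mathcal L$ is a countable family of $M$-cells each of which meets $W$, then $K\cap(\bigcup\mathcal L)^\perp\neq\emptyset$.
\item\label{2.cells} If $L\subseteq K$ is an $M$-cell, then $K\cap L^\perp\neq\emptyset$.
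\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{1.cells} By Lemma~\ref{L.bounds}, some countable $A\subseteq W$ contains an upper and a lower bound for each member of $\mathcal L$. By convexity (\S\ref{S.perp}), $A^\perp\subseteq(\bigcup\mathcal L)^\perp$.

\eqref{2.cells} Fix $x'\in L$ and $x\in K$ such that $x\perp x'$. By Lemma~\ref{L.cover}, $x'$ belongs to some $W\in M$ that is thin in $K$. Apply \eqref{1.cells} to $W$ and $\{L\}$.
\end{proof}

\section{Proofs of Theorem~\ref{T.1} and Theorem~\ref{T.2}}

In \cite{FM}, splitting models are obtained from stationary reflection. Here they come from a specializing function. The first claim below adapts Kurepa's diagonal argument that the tree of well-ordered sets of rationals is not special. For a related use of a countable model against a strategy in a game, see~\cite{BC}.

\begin{prop}\label{P.split}
If $T(P)$ is special, then every model splits $P$.
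\end{prop}

\begin{proof}
Fix a model $M$ and $x\in P$. By elementarity there is a specializing function $f\in M$ for $T(P)$. In this proof, `neighbourhood' means `$M$-neighbourhood of $x$'.

Say that $x$ is \emph{approached from below} if every neighbourhood meets $M\cap\dn x$, and \emph{approached from above} if every neighbourhood meets $M\cap\up x$. Since neighbourhoods are closed under finite intersections, there is a neighbourhood $U_0$ with the following property: if $U_0$ meets $M\cap\dn x$ then $x$ is approached from below, and if it meets $M\cap\up x$ then $x$ is approached from above.

A \emph{position} is a pair $(s,U)\in M$ such that $s$ is an antichain sequence and $U$ is a neighbourhood included in $U_0\cap(\ran s)^\perp$. For a position $(s,U)$ and $n<\omega$, the set
\[
\cA(s,U,n)=\{t\in T(P):\ran t\subseteq U,\ f(s\cat t)=n\}
\]
belongs to $M$.

\begin{claim}\label{C.1}
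There are a position $(s,U)$ and $n<\omega$ such that $\cA=\cA(s,U,n)$ has the following properties.
\begin{enumerate}
\item[(i)] No $t\in\cA\cap M$ satisfies $\ran t\subseteq x^\perp$.
\item[(ii)] For every neighbourhood $W$ there is $t\in\cA$ whose last term is $x$ and whose other terms belong to $W\cap M$.
\end{enumerate}
\end{claim}

\begin{proof}
Suppose not. Starting with the empty sequence $s_0$ and with $U_0$, define positions $(s_n,U_n)$ as follows. If (i) fails for $\cA(s_n,U_n,n)$, fix a counterexample $t_n\in M$ and let
\[
s_{n+1}=s_n\cat t_n,\qquad U_{n+1}=U_n\cap(\ran t_n)^\perp.
\]
Otherwise (ii) fails for $\cA(s_n,U_n,n)$. In this case fix a counterexample $W_n$ and let
\[
s_{n+1}=s_n,\qquad U_{n+1}=U_n\cap W_n.
\]
The sequence $r=(\bigcup_k s_k)\cat x$ belongs to $T(P)$. Let $n=f(r)$.

If the first case occurred at stage $n$, then $s_{n+1}\in T(P)$ is a proper initial segment of $r$ with $f(s_{n+1})=n$, which is impossible. So the second case occurred. Write $r=s_n\cat t$. Each term of $t$ other than the last is a term of some $t_k$ with $k>n$, and $\ran t_k\subseteq U_k\cap M\subseteq U_n\cap W_n\cap M$. The last term of $t$ is $x$. Thus $t$ belongs to $\cA(s_n,U_n,n)$ and contradicts the choice of $W_n$.
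\end{proof}

Fix $\cA$ as in Claim~\ref{C.1}. Call a subset of $P$ \emph{large} if it includes the range of a member of $\cA$. This notion is definable from $\cA\in M$. By (ii), every neighbourhood is large. By (i) and elementarity,
\begin{equation}\label{Eq.large}
\text{no large set that belongs to $M$ is included in $x^\perp$.}
\end{equation}

\begin{claim}\label{C.2}
Let $W$ be a neighbourhood. If $x$ is approached from below, then $W\cap\up x$ is large. If $x$ is approached from above, then $W\cap\dn x$ is large.
\end{claim}

\begin{proof}
We prove the first assertion; the second is dual. If it fails, then
\[
W'=\{z\in P: W\cap\up z\text{ is not large}\}
\]
is a neighbourhood, so there is $z\in W'\cap M$ with $z\leq x$. But then $W\cap\up z$ is a neighbourhood, and therefore large.
\end{proof}

Let $Y$ be the set of all $y\in P$ for which there is $t\in\cA$ with last term $y$ such that every other term $a$ of $t$ satisfies the following.
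\begin{enumerate}
\item[(a)] If $x$ is approached from below, then $a^\perp\cap\up y$ is large.
\item[(b)] If $x$ is approached from above, then $a^\perp\cap\dn y$ is large.
\end{enumerate}
This definition depends on $x$ only through two fixed truth values, so $Y\in M$. We will show that $Y$ is an $M$-witness for $x$.

By (ii) there is $t\in\cA$ whose last term is $x$ and whose other terms belong to~$M$. For each such term $a$ the set $a^\perp$ is a neighbourhood. Claim~\ref{C.2} therefore shows that $x\in Y$.

Suppose that $y\in Y\cap M$ and $y\perp x$. By elementarity, some $t\in\cA\cap M$ shows that $y\in Y$. By (i), some term $a$ of $t$ is comparable with $x$. Then $a\neq y$ and $a\in U_0\cap M$.

Consider the case $a\leq x$. By the choice of $U_0$, the point $x$ is approached from below. So $a^\perp\cap\up y$ is large by (a), and it belongs to $M$. Let $z$ be one of its elements. If $z\leq x$ then $y\leq x$, and if $x\leq z$ then $a\leq z$. Both are false, and hence $a^\perp\cap\up y\subseteq x^\perp$. This contradicts \eqref{Eq.large}. In the case $x\leq a$, the set $a^\perp\cap\dn y$ contradicts \eqref{Eq.large} in the same way.
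\end{proof}

For the next three lemmas we assume that $T(P)$ has a specializing function~$f$ and that $P$ contains no Perles sequence. By Proposition~\ref{P.split}, all models split $P$.

By recursion on $\alpha<\omega_1$ we define a family $\cK_\alpha$ of pairwise disjoint connected subsets of $P$, called the \emph{nodes} of level $\alpha$. A node is \emph{proper} if it has more than one element, and each proper node $K$ will be assigned a model $M_K$.
\begin{enumerate}
\item $\cK_0$ is the set of components of $P$.
\item For a proper $K\in\cK_\alpha$, choose a model $M_K$ such that $K\in M_K$ and $M_J\subseteq M_K$ for each of the countably many nodes $J\supseteq K$ of lower level. The \emph{children} of $K$ are the components of the sets $K\cap R$, where $R$ ranges over the $\equiv_{M_K}$-classes. Let $\cK_{\alpha+1}$ consist of the children of all proper nodes in $\cK_\alpha$.
\item For a limit $\alpha$, let $\cK_\alpha$ consist of the components of all nonempty sets $\bigcap_{\beta<\alpha}K_\beta$, where $K_\beta\in\cK_\beta$ for $\beta<\alpha$.
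\end{enumerate}
The children of $K$ are $M_K$-cells. By Lemma~\ref{L.cells}\eqref{2.cells} they are strictly smaller than $K$, so a node determines its level. We write $K_\alpha(x)$ for the node of level $\alpha$ that contains $x$, if there is one. When this node is proper, $M_\alpha(x)$ denotes its model.

\begin{lemma}\label{L.tree}
For every $x\in P$ there is $\rho(x)<\omega_1$ such that $K_{\rho(x)}(x)=\{x\}$. If $x\perp x'$, then there is $\eta<\min\{\rho(x),\rho(x')\}$ such that $K_\alpha(x)=K_\alpha(x')$ for all $\alpha\leq\eta$ and $x\not\equiv_{M_\eta(x)}x'$.
\end{lemma}

\begin{proof}
The sequence of nodes $K_\alpha(x)$ can stop only at a singleton. Suppose that it is defined for all $\alpha<\omega_1$. By Lemma~\ref{L.cells}\eqref{2.cells} we can choose
\[
y_\alpha\in K_\alpha(x)\cap K_{\alpha+1}(x)^\perp .
\]
For $\alpha<\beta$ we have $y_\beta\in K_{\alpha+1}(x)$, and so $y_\alpha\perp y_\beta$. This gives an uncountable chain in $T(P)$, on which $f$ would be injective. Hence $\rho(x)$ exists.

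Now suppose $x\perp x'$. These points lie in the same component of any set that contains both. So they share a node of level $0$, and they share a node of a limit level if they do so at all lower levels. A shared node is proper. Hence there is a largest level $\eta$ at which they share a node, and $\eta<\min\{\rho(x),\rho(x')\}$. If $x\equiv_{M_\eta(x)}x'$ held, they would share a child of this node.
\end{proof}

Finitely many witnesses suffice for all the models attached to a point.

\begin{lemma}\label{L.finite}
For every $x\in P$ there are $k<\omega$, ordinals
\[
0=\eta_0<\eta_1<\dots<\eta_k=\rho(x),
\]
and sets $Y_i$, for $i<k$, such that $Y_i$ is an $M_\alpha(x)$-witness for $x$ whenever $\eta_i\leq\alpha<\eta_{i+1}$.
\end{lemma}

\begin{proof}
By induction on $\eta\leq\rho(x)$ we prove the statement with $\eta$ in place of $\rho(x)$. For $\eta=0$ take $k=0$. For $\eta>0$, the model $N=\bigcup_{\alpha<\eta}M_\alpha(x)$ splits~$P$. Fix an $N$-witness $Y$ for $x$, and $\beta<\eta$ such that $Y\in M_\beta(x)$. Then $Y$ is an $M_\alpha(x)$-witness for $x$ whenever $\beta\leq\alpha<\eta$. Append $\eta$ and $Y$ to the lists that the inductive hypothesis provides for $\beta$.
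\end{proof}

We need to describe the ordinals $\eta_i$ by natural numbers, in a way on which any two incomparable points agree. This is the second use of $f$. For each proper node $K$, enumerate (with repetitions if necessary) the sets in $M_K$ that are thin in $K$ as $W^m_K$, for $m<\omega$.

\begin{lemma}\label{L.tags}
For every $m<\omega$ there is a function $h_m$ from the proper nodes into $\omega$ such that $h_m(K)\neq h_m(K')$ whenever $K'$ is included in a child of $K$ that meets $W^m_K$.
\end{lemma}

\begin{proof}
Fix $m$. Call a child of $K$ \emph{marked} if it meets $W^m_K$. By recursion on the level we define $h_m$, together with antichain sequences $s_K$ such that $K\subseteq(\ran s_K)^\perp$ and $s_{K'}$ extends $s_K$ whenever $K'\subseteq K$. At level $0$ let $s_K$ be empty. At a limit level let $s_K$ be the union of the sequences $s_J$ over all nodes $J\supsetneq K$.

Suppose that $K$ is proper and $s_K$ has been defined. Let
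\[
B=\{f(s_K\cat y):y\in K\}.
\]
We claim that some $n\in B$ has the following property: for every marked child $L$ of $K$ there is $y_L\in K\cap L^\perp$ with $f(s_K\cat y_L)=n$. If not, for each $n\in B$ fix a marked child $L_n$ for which there is no such point. By Lemma~\ref{L.cells}\eqref{1.cells} there is $y\in K$ that belongs to $L_n^\perp$ for all $n\in B$. For $n=f(s_K\cat y)$ this contradicts the choice of $L_n$.

Fix such $n$ and $y_L$, and let $h_m(K)=n$. Let $s_L=s_K\cat y_L$ if the child $L$ is marked, and $s_L=s_K$ otherwise. This completes the recursion.

Suppose that a proper node $K'$ is included in a marked child $L$ of $K$. Then $h_m(K)=f(s_L)$, and $h_m(K')=f(s_{K'}\cat y)$ for some $y\in K'$. Since $s_{K'}\cat y$ properly extends $s_L$, these values differ.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.2}]
If $P$ is a $\sigma$-chain, then $T(P)$ is special by Lemma~\ref{L.special}, and $P$ contains no Perles sequence by Lemma~\ref{L.Perles}.

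For the converse we use the nodes and the functions $h_m$ constructed above. For each proper node $K$, enumerate the subsets of $P$ that belong to $M_K$ as $Y^j_K$, for $j<\omega$.

Given $x\in P$, fix $k$, $\eta_i$ and $Y_i$ as in Lemma~\ref{L.finite}. For $i<k$ write $K^i=K_{\eta_i}(x)$. Choose $j_i<\omega$ such that $Y_i=Y^{j_i}_{K^i}$. By Lemma~\ref{L.cover}, choose a finite $E_i\subseteq\omega$ such that
\begin{equation}\label{Eq.E}
K^i\cap x^\perp\subseteq\bigcup_{m\in E_i}W^m_{K^i}.
\end{equation}
Let $c(x)$ be the finite sequence
\[
c(x)=\Bigl(\bigl(j_i,\ E_i,\ (h_m(K^i):m\in E_i)\bigr):i<k\Bigr).
\]
The function $c$ has countable range. We will prove that its fibres are chains.

Suppose that $c(x)=c(x')$ and $x\perp x'$. Then $k$, $j_i$ and $E_i$ are the same for both points. Let $\eta'_i$ and $Y'_i$ denote the ordinals and witnesses chosen for $x'$, and let $\eta$ be as in Lemma~\ref{L.tree}.

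\begin{claim}\label{C.agree}
If $i\leq k$ and $\min\{\eta_i,\eta'_i\}\leq\eta$, then $\eta_i=\eta'_i$.
\end{claim}

\begin{proof}
We have $i<k$, since $\eta_k=\rho(x)$ and $\eta_k'=\rho(x')$ both exceed $\eta$. If the claim fails, by symmetry we may assume $\eta_i<\eta'_i$. Let $K=K_{\eta_i}(x)$ and $K'=K_{\eta'_i}(x')$. Since $\eta_i\leq\eta$, we have $x'\in K\cap x^\perp$. By \eqref{Eq.E}, $x'\in W^m_K$ for some $m\in E_i$. The child $K_{\eta_i+1}(x')$ of $K$ therefore meets $W^m_K$, and it includes $K'$. Lemma~\ref{L.tags} gives $h_m(K)\neq h_m(K')$, contradicting $c(x)=c(x')$.
\end{proof}

Fix $i<k$ such that $\eta_i\leq\eta<\eta_{i+1}$. Claim~\ref{C.agree}, applied to $i$ and to $i+1$, shows that $\eta'_i=\eta_i$ and $\eta<\eta'_{i+1}$. Thus $K_{\eta'_i}(x')=K^i$, and
\[
Y'_i=Y^{j_i}_{K^i}=Y_i.
\]
With $M=M_\eta(x)=M_\eta(x')$, this set is an $M$-witness for both $x$ and $x'$. Since $x\not\equiv_M x'$, Lemma~\ref{L.same} shows that $x$ and $x'$ are comparable. This contradiction completes the proof.
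\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.1}]
The first two implications are known (see \cite{T83} and \cite{Dorais}), and we recall the arguments.

\eqref{1.T} $\rightarrow$ \eqref{2.T}: Order the intervals by letting $I<J$ if every point of $I$ precedes every point of $J$. The chains of this poset are exactly the subfamilies of pairwise disjoint intervals.

\eqref{2.T} $\rightarrow$ \eqref{3.T}: Given a tree $T$, fix any linear ordering of its underlying set. Identify each $t\in T$ with the enumeration of $\{s:s\leq t\}$ in the tree order, and order these sequences lexicographically, putting a sequence before its proper extensions. In this linear order each $I_t=\{u\in T:t\leq u\}$ is an interval, and $I_s\cap I_t\neq\emptyset$ if and only if $s$ and $t$ are comparable in $T$. Hence $S\subseteq T$ is special if and only if $\{I_t:t\in S\}$ is a union of countably many subfamilies of pairwise disjoint intervals.

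\eqref{3.T} $\rightarrow$ \eqref{1.T}: Suppose that every subset of $P$ of size less than $\kappa$ is a $\sigma$-chain. Since $\kappa\geq\aleph_2$, Lemma~\ref{L.Perles} shows that $P$ contains no Perles sequence. By Lemma~\ref{L.special}, every subset of $T(P)$ of size less than $\kappa$ is special. By \eqref{3.T} the tree $T(P)$ is special, and by Theorem~\ref{T.2} the poset $P$ is a $\sigma$-chain.

For $\kappa=\aleph_2$, statement \eqref{1.T} is Galvin's conjecture and statement \eqref{2.T} is Rado's conjecture.
\end{proof}

\section{Some examples concerning splitting models}

The following examples show that neither condition in Theorem~\ref{T.2} can be dropped, or replaced by its most obvious weakening.

\begin{example}
Every model may split a poset that is not a $\sigma$-chain. Let $P=\omega_1\times\omega_1$ with the coordinatewise order, as in \cite{Perles}. Its antichains are finite, so the length function specializes $T(P)$. By Proposition~\ref{P.split}, every model splits $P$. However, $x_\xi=(\xi,\xi)$ is a Perles sequence, with $y_{\alpha\beta}=(\alpha,\beta+1)$.
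\end{example}

\begin{example}
There is a poset with no uncountable antichain and no Perles sequence that is not split by any model. Take Sierpi\'nski's poset: fix distinct reals $r_\xi$, for $\xi<\omega_1$, and put $\xi$ below $\eta$ if $\xi\leq\eta$ and $r_\xi\leq r_\eta$. All of its chains and antichains are countable.

Let $M$ be a model. By elementarity we may assume that the sequence of reals belongs to $M$. Let $\delta=M\cap\omega_1$ and let $Y$ be an $M$-neighbourhood of~$\delta$. Since $\delta\notin M$, the real $r_\delta$ is not the maximum of $\{r_\xi:\xi\in Y\}$. So there are a rational $q$ and $\xi\in Y$ with $r_\delta<q<r_\xi$, and by elementarity we may take $\xi\in M$. Then $\xi\perp\delta$. Thus $\delta$ has no $M$-witness. By Proposition~\ref{P.split}, the tree of antichains is not special, although it has no uncountable branch.
\end{example}

Abraham and Pouzet showed that a poset with no infinite antichains is a $\sigma$-chain unless it contains a copy of $[\omega_1]^2$ or of its dual (\cite{AP}). Here $[\omega_1]^2$ is the set of pairs $\alpha<\beta<\omega_1$, ordered coordinatewise. These two posets cannot take the place of Perles sequences in Theorem~\ref{T.2}.

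\begin{example}
Let $P=\{(\alpha,\beta):\alpha\leq\beta<\omega_1\}$, and let $(\alpha,\beta)\leq(\gamma,\delta)$ if either $\beta\leq\gamma$, or $\alpha=\gamma$ and $\beta\leq\delta$. Again $x_\xi=(\xi,\xi)$ is a Perles sequence, with $y_{\alpha\beta}=(\alpha,\beta+1)$. So $P$ is not a $\sigma$-chain.

Fix injections $e_\beta\colon\beta+1\to\omega$. The terms of an antichain sequence that begins with $(\alpha,\beta)$ have distinct first coordinates, none greater than $\beta$. If $t\in T(P)$ has first term $(\alpha,\beta)$ and last term $(\gamma,\delta)$, let $f(t)=e_\beta(\gamma)$. This function specializes $T(P)$.

Since $P$ is well-founded, it contains no copy of the dual of $[\omega_1]^2$. A strictly increasing $\omega_1$-sequence in $P$ generates, as a down-set, either $P$ or one of the sets $D_\alpha=\dn\{(\alpha,\beta):\alpha\leq\beta<\omega_1\}$. No $D_\alpha$ is included in another. The first three rows of a copy of $[\omega_1]^2$ would generate three strictly increasing down-sets of this kind, and so there is no such copy.
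\end{example}

\section{Concluding Remarks}

By Theorem~\ref{T.1}, Galvin's conjecture holds in every model of Rado's conjecture. These include the Levy collapse of a supercompact cardinal to $\aleph_2$ (\cite{T83}) and the Mitchell collapse of a strongly compact cardinal, where $2^{\aleph_0}=\aleph_2$ (\cite{T93}; see \cite[\S2]{Zhang}). Rado's conjecture is consistent, relative to large cardinals, with the failure of the weak reflection principle (see \cite[\S2]{Zhang}). The stationary reflection that produces splitting models in \cite{FM} was therefore not available to us, and it does not follow from Galvin's conjecture either.

We do not know whether Theorem~\ref{T.2} has an analog for unions of $\mu$ chains when $\mu$ is uncountable. The recursion in Claim~\ref{C.1} stays inside the model because it has no limit stages, and Lemma~\ref{L.finite} applies that claim to unions of chains of models, which need not be closed under infinite sequences.

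\begin{thebibliography}{99}

\bibitem{AP} U. Abraham and M. Pouzet, \emph{The chain covering number of a poset with no infinite antichains}, arXiv:2211.03228.

\bibitem{Bandlow} I. Bandlow, \emph{A characterization of Corson-compact spaces}, Comment. Math. Univ. Carolin. \textbf{32} (1991), 545--550.

\bibitem{BC} W. Brian and S. Clontz, \emph{Elementary submodels, coding strategies, and an infinite real number game}, preprint, 2022.

\bibitem{Dilworth} R. P. Dilworth, \emph{A decomposition theorem for partially ordered sets}, Ann. of Math. (2) \textbf{51} (1950), 161--166.

\bibitem{Dorais} F. G. Dorais, \emph{A note on conjectures of F. Galvin and R. Rado}, Canad. Math. Bull. \textbf{56} (2013), 317--325.

\bibitem{Dow} A. Dow, \emph{An introduction to applications of elementary submodels to topology}, Topology Proc. \textbf{13} (1988), 17--72.

\bibitem{FM} I. Farah and M. Magidor, \emph{Corson reflections}, arXiv preprint, May 2019.

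\bibitem{Honzik} R. Honzik, \emph{Compactness for small cardinals in mathematics: principles, consequences, and limitations}, arXiv:2510.27618.

\bibitem{Perles} M. A. Perles, \emph{On Dilworth's theorem in the infinite case}, Israel J. Math. \textbf{1} (1963), 108--109.

\bibitem{Rado} R. Rado, \emph{Theorems on intervals of ordered sets}, Discrete Math. \textbf{35} (1981), 199--201.

\bibitem{Salinas} R. Salinas Schmeis, \emph{General criterion for a poset to admit a partition into $\omega$-chains}, arXiv:2610.29056.

\bibitem{T83} S. Todor\v cevi\'c, \emph{On a conjecture of R. Rado}, J. London Math. Soc. (2) \textbf{27} (1983), 1--8.

\bibitem{T93} S. Todor\v cevi\'c, \emph{Conjectures of Rado and Chang and cardinal arithmetic}, Finite and infinite combinatorics in sets and logic (Banff, 1991), Kluwer, 1993, pp.~385--398.

\bibitem{T11} S. Todor\v cevi\'c, \emph{Combinatorial dichotomies in set theory}, Bull. Symbolic Logic \textbf{17} (2011), 1--72.

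\bibitem{Zhang} J. Zhang, \emph{Rado's Conjecture and its Baire version}, arXiv:1712.02455.

\end{thebibliography}

\end{document}
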